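\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}

\title[Droplets in the Long-Range Ising Model]{Zero-Temperature Droplets in the Long-Range Ising Model and Affine Curve Shortening}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We study the zero-temperature Glauber dynamics of the Ising model on $\Z^d$ with couplings $\|x-y\|^{-d-s}$. Planar simulations have indicated a dynamical exponent $4/3$, independent of $s$, in place of the diffusive value $2$. We determine the exponent for the lifetime of a droplet for all $d\geq2$ and $s>0$. In the plane, it equals $4/3$ exactly when $s\geq1$. For $s>1$, we prove that convex planar droplets converge to the affine curve shortening flow. The speed is obtained from a cell problem that we can analyze only for generic normal directions. Following an idea of Morfe, we show that the other directions can be ignored because nearly flat interfaces move slowly. \end{abstract}

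\maketitle

\section{Introduction}

\subsection{Overview} Fix $d\geq2$ and $s>0$. Let $J(y)=\|y\|^{-d-s}$ for $y\in\Z^d\setminus\{0\}$ and $J(0)=0$. We identify a spin configuration with its set $A\subseteq\Z^d$ of plus spins, which will always be finite. The field at a site $x$ is
\begin{equation}\label{E: field}
H_A(x)=\sum_{y\in\Z^d}J(y)\,(2\chi_A(x+y)-1).
\end{equation}
In the \emph{zero-temperature Glauber dynamics}, each spin is updated at rate one and takes the sign of its field. If the field vanishes, the spin is kept. (This convention matters for at most countably many $s$, since \eqref{E: field} is analytic in $s$ and tends to $-\infty$ as $s\to0^+$.)

A droplet of plus spins of size $L$ eventually disappears. We ask how long this takes and which geometric motion is seen as $L\to\infty$. For nearest-neighbor couplings in the plane, the lifetime is of order $L^2$, which is known as the Lifshitz law, and the normal velocity $V$ is an anisotropic multiple of the curvature $\kappa$. We prove that a power-law tail changes both answers, however fast it decays. If $d=2$ and $s>1$, the lifetime is of order $L^{4/3}$ and the limiting motion is
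\begin{equation}\label{E: velocity}
\alpha V=\kappa^{1/3}.
\end{equation}
The constant $\alpha$ does not depend on the normal direction, so the limit is invariant under all area-preserving affine maps.

\subsection{Motivation} The continuum theory of Bray and Rutenberg \cite{BR} predicts that structures of size $L$ relax in time $L^z$, where $z=\min\{1+s,2\}$. In 2021, Agrawal, Corberi, Lippiello, Politi, and Puri \cite{ACLPP} and Christiansen, Majumder, and Janke \cite{CMJ} found that this fails on the square lattice at zero temperature. Their domains grow like $t^{3/4}$, apparently regardless of $s$, and \cite{ACLPP} proposes $z=4/3$ as a universal exponent. The evidence consists of simulations and arguments for simplified models. To our knowledge, the exponent has not been proved for any $s$, and no law of motion for the interfaces has been identified.

We settle the question for single droplets, which is the setting in which the Lifshitz law is usually made rigorous. We do not treat coarsening from a random initial configuration.

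\subsection{Main results} Let $\mathcal T_L$ be the time at which the dynamics started from $\overline B(0,L)\cap\Z^d$ reaches the empty set, and put
\[
z=\frac{2d}{d+1}\quad\text{if }s\geq1,\qquad z=\frac{d(1+s)}{d+s}\quad\text{if }s<1.
\]

\begin{theorem}\label{T: lifetime} If $d\geq2$ and $s\neq1$, there is a $C=C(d,s)$ such that
\[
C^{-1}L^z\leq\E\mathcal T_L\leq CL^z\quad\text{for }L\geq C.
\]
If $s=1$, this holds with the lower bound multiplied by $(\log L)^{-(d-1)/(d+1)}$. In all cases, $\mathcal T_L/\E\mathcal T_L\to1$ in probability.
\end{theorem}

The dynamics preserves inclusions, so the same bounds apply to any droplet lying between two balls of comparable radii. In the plane, the theorem confirms the value $4/3$ for $s\geq1$ and shows that the droplet exponent is not universal. The deviation is numerically small: at $s=4/5$, one has $1/z=7/9$.

For a compact convex $K\subseteq\R^2$ with nonempty interior, let $u_K(x)$ be the time at which the flow $V=\kappa^{1/3}$ started from $\partial K$ reaches $x$, with $u_K=0$ outside $K$ (see Appendix \ref{A: arrival}). When the dynamics starts from $LK\cap\Z^2$, each plus spin flips once and no other flips occur (see Section \ref{S: erosion}). Let $T_L(x)$ be the flip time of $x$, with $T_L=0$ outside $LK$.

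\begin{theorem}\label{T: main} Let $d=2$ and $s>1$. There is an $\alpha=\alpha(s)\in(0,\infty)$ with the following property. For each $K$ as above and each $\delta>0$, there is a $c>0$ such that, for all large $L$,
\[
\PP\Big(\max_{x\in\Z^2}\big|L^{-4/3}T_L(x)-\alpha\,u_K(x/L)\big|>\delta\Big)\leq\exp(-cL^{4/3}).
\]
\end{theorem}

Here is the picture behind the exponent. In \eqref{E: field}, the terms $y$ and $-y$ cancel unless the spins at $x\pm y$ agree. Near the boundary of a disc of radius $L$, the shortest vectors that escape this cancellation typically lie in a box of unit area, with length $L^{1/3}$ and thickness $L^{-1/3}$. The boundary retreats by about one thickness per unit time.

Rescaling this box to a square turns $\Z^2$ into a unimodular lattice that depends very sensitively on the normal direction. We show that the resulting cell problem has one and the same speed for \emph{almost every} lattice. This leaves a set of \emph{resonant} directions about which the cell problem says nothing. It contains any given rational direction once $L$ is large, because the rescaled lattice degenerates there.

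The way around this comes from Morfe's work on the Allen-Cahn equation with periodic mobility \cite{Morfe}, where the cell problem is ill-posed in rational directions. He showed that a curvature flow is determined by its velocity in irrational directions, as long as flat pieces of the interface are known to move slowly. The reason is that a contact point with a test function can be perturbed until either the normal is irrational or the contact is flat. We use the same dichotomy. Since our resonant set has positive measure and changes with $L$, we make the perturbation before passing to the limit.

\subsection{Related literature} For nearest-neighbor couplings, Spohn \cite{Spohn} derived the anisotropic curvature law. Chayes, Schonmann, and Swindle \cite{CSS} proved a Lifshitz law for the area, and Lacoin, Simenhaus, and Toninelli \cite{LST} obtained the scaling limit of convex planar droplets. Theorem \ref{T: main} is the long-range counterpart of their result. For bounds in higher dimensions, see \cite{CMST,Lacoin}.

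The exponent $2d/(d+1)$ is familiar from convex hull peeling. Har-Peled and Lidick\'y \cite{HL} showed that an $L\times L$ grid has on the order of $L^{4/3}$ convex layers, and Yan \cite{Yan} established the order $L^{2d/(d+1)}$ in all dimensions. Eppstein, Har-Peled, and Nivasch \cite{EHN} conjectured that grid peeling converges to \eqref{E: velocity}, and Rote, R\"uber, and Saghafian \cite{RRS} verified this for parabolas with a rational axis. Calder and Smart \cite{CS} proved convergence for random point sets, and we follow them in posing the cell problem on a parabola. In contrast to peeling, the Ising dynamics is nonlocal and has no exact affine symmetry, and we cannot assume that it keeps droplets convex.

We borrow several other tools. Half-relaxed limits are used as in Barles and Souganidis \cite{BS}. Modifying planar test functions near finitely many exceptional normals goes back at least to Gurtin, Soner, and Souganidis \cite{GSS}. Lemma \ref{L: moments} is an exponential version of a variance bound of Aldous \cite{Aldous}. Section \ref{S: width} uses a discrete form of Jensen's lemma \cite{CIL}.

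\subsection{Outline of the paper} Section \ref{S: strategy} reduces both theorems to three propositions. Section \ref{S: shrinking} bounds the speed from above in all directions, and Section \ref{S: upper} bounds the lifetime from above. Section \ref{S: cell} is about the cell problem. Sections \ref{S: generic} and \ref{S: resonant} treat the two sides of the dichotomy. Appendix \ref{A: moments} contains the probabilistic lemmas, and Appendix \ref{A: arrival} concerns $u_K$.

\subsection{Notation} The Euclidean inner product and norm are $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$. We write $J(S)=\sum_{y\in S}J(y)$, and likewise for other kernels. The sphere $S^{d-1}$ carries its uniform probability measure. In the plane, $n(\theta)=(\cos\theta,\sin\theta)$, $n^\perp(\theta)=(\sin\theta,-\cos\theta)$, and
\[
W=L^{1/3}.
\]
The constants $c,C>0$ may change from line to line and never depend on $L$.

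\section{Strategy of Proof}\label{S: strategy}

\subsection{Reduction to an Erosion}\label{S: erosion} Pairing $y$ with $-y$ in \eqref{E: field} gives
\begin{equation}\label{E: pairing}
H_A(x)=J(I_A(x))-J(O_A(x)),
\end{equation}
where $I_A(x)$ is the set of $y$ such that both $x\pm y$ are in $A$, and $O_A(x)$ is the set of $y$ such that neither is. In particular, $H_A(x)<0$ if $x$ is outside the convex hull of $A\setminus\{x\}$.

Call $x\in A$ \emph{unstable} if $H_A(x)<0$. The \emph{erosion} started from a finite set $A$ is the Markov chain $(A_t)_{t\geq0}$ in which each unstable site is removed at rate one. Extreme points are unstable, so the chain reaches the empty set. Suppose $A$ consists of the lattice points of a convex set. Then $H_A<0$ outside $A$, and this property survives the removal of an unstable site. For such $A$, the Glauber dynamics is therefore the erosion.

From now on, we only consider the erosion. Let $T_A(x)$ be the removal time of $x$, with $T_A=0$ outside $A$, and let $\tau_A(x)=\E T_A(x)$. Since $H_A(x)$ increases with $A$, using common update times shows that $T_A$ is stochastically increasing in $A$. An unstable site stays unstable, so we can also build the erosion from independent mean-one exponential variables $(\xi_x)$:
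\begin{equation}\label{E: static}
T_A(x)=\xi_x+\inf\{t\geq0\mid H_{A_t}(x)<0\}\quad(x\in A),\qquad A_t=\{T_A>t\}.
\end{equation}
The next two lemmas are proved in Appendix \ref{A: moments}.

\begin{lemma}\label{L: moments} If $T=T_A(x)$ or $T=\max_xT_A(x)$, then $\E e^{\lambda T}\leq(1-\lambda)^{-\E T}$ for all $\lambda\in(-\infty,1)$.
\end{lemma}

\begin{lemma}\label{L: restart} If $D\subseteq A$, $x\in D$, and $\lambda\in(0,1)$, then
\begin{align}
\E e^{\lambda T_A(x)}&\leq(1-\lambda)^{-\tau_D(x)}\Big(1+\sum_{y\in A\setminus D}\E e^{\lambda T_A(y)}\Big),\label{E: outer restart}\\
\E e^{-\lambda T_A(x)}&\leq(1+\lambda)^{1-\tau_D(x)}\sum_{y\in D}\E e^{-\lambda T_A(y)}.\label{E: inner restart}
\end{align}
\end{lemma}

\subsection{Steps of the Proof} Theorem \ref{T: lifetime} follows from Lemma \ref{L: moments}, Markov's inequality, and the next two results.

\begin{prop}\label{P: lower} If $D=\overline B(0,L)\cap\Z^d$ and $L$ is large, then $\tau_D(0)\geq cL^z$ when $s\neq1$, and $\tau_D(0)\geq cL^z(\log L)^{-(d-1)/(d+1)}$ when $s=1$.
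\end{prop}

\begin{prop}\label{P: upper} For every $s>0$ and all large $L$, we have $\E\mathcal T_L\leq CL^z$.
\end{prop}

Now let $d=2$ and $s>1$, and fix $K$. For $0<|\lambda|<1$, set
\[
m_L^\lambda(x)=\lambda^{-1}\log\E e^{\lambda T_L(x)},\qquad c_\lambda=-\lambda^{-1}\log(1-\lambda).
\]
Note that $c_\lambda\to1$ as $\lambda\to0$. For $\lambda\in(0,1)$, Jensen's inequality, Lemma \ref{L: moments}, and Proposition \ref{P: upper} give
\begin{equation}\label{E: order}
0\leq m_L^{-\lambda}\leq\E T_L\leq m_L^\lambda\leq c_\lambda\E T_L\leq Cc_\lambda W^4.
\end{equation}
Hence the following half-relaxed limits are bounded and vanish outside $K$:
\[
\overline w(x)=\limsup_{L\to\infty,\ y/L\to x}W^{-4}m_L^\lambda(y),\qquad
\underline w(x)=\liminf_{L\to\infty,\ y/L\to x}W^{-4}m_L^{-\lambda}(y).
\]
They are upper and lower semi-continuous, respectively. The heart of the paper is the fact that they satisfy \eqref{E: velocity} in the viscosity sense, up to the factors $c_{\pm\lambda}$.

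\begin{prop}\label{P: main} There is an $\alpha\in[0,\infty]$, depending only on $s$, such that the following holds. Let $\varphi$ be smooth near $x_0$ and suppose that, for some $a,\kappa>0$ and $n\in S^1$,
\[
D\varphi(x_0)=an,\qquad\langle D^2\varphi(x_0)n^\perp,n^\perp\rangle=-a\kappa.
\]
\begin{itemize}
\item[(a)] If $\overline w-\varphi$ has a local maximum at $x_0$ and $\overline w(x_0)>0$, then $a\kappa^{1/3}\leq c_\lambda\alpha$.
\item[(b)] If $\underline w-\varphi$ has a local minimum at $x_0\in\operatorname{int}K$, then $a\kappa^{1/3}\geq c_{-\lambda}\alpha$.
\end{itemize}
\end{prop}

\begin{proof}[Proof of Theorem \ref{T: main}] Apply \eqref{E: inner restart} with $D$ a lattice ball of radius $\rho L$. The sum has $O(L^2)$ terms, so Proposition \ref{P: lower} yields
\begin{equation}\label{E: peak}
\underline w(x)\geq\min_{\overline B(x,\rho)}\underline w+c\rho^{4/3}\quad\text{if }\overline B(x,\rho)\subseteq\operatorname{int}K.
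\end{equation}
Below, $\Omega$ is a smooth convex body with positive curvature, $u=u_\Omega$, and $x^*$ is the unique maximum point of $u$, with $t^*=u(x^*)$. At every other interior point, $u$ is smooth and satisfies $a\kappa^{1/3}=1$.

Let $\Omega\subseteq\operatorname{int}K$, $0<\beta<c_{-\lambda}\alpha$, and $0<t_1<t_2<t^*$. Take $\rho>0$ with $\overline B(x^*,\rho)\subseteq\{u>t_2\}$. Choose a smooth $f$ with $0<f'\leq\beta$, $f(t)=\beta t$ on $[0,t_1]$, and $f(t^*)-f(t_2)<c\rho^{4/3}$. A negative minimum of $\underline w-f(u)$ over $\Omega$ cannot occur on $\partial\Omega$. It cannot occur at $x^*$ by \eqref{E: peak}, nor elsewhere by Proposition \ref{P: main}(b). Thus $\underline w\geq\beta\min\{u,t_1\}$. Since $\underline w$ is bounded, $\alpha<\infty$. Varying $\beta$, $t_1$, and $\Omega$ and using Lemma \ref{L: arrival}, we get $\underline w\geq c_{-\lambda}\alpha u_K$.

Next, let $K+\overline B(0,\rho)\subseteq\operatorname{int}\Omega$ with $\rho>0$, and let $\beta>c_\lambda\alpha$. Suppose the maximum of $\overline w(x)-\beta u(x+\zeta)$ over $x\in K$ and $\|\zeta\|\leq\rho$ is positive, and is attained at $(x_0,\zeta_0)$. Then $\overline w(x_0)>0$. Also $x_0+\zeta_0\neq x^*$, since $\zeta_0$ minimizes $u(x_0+\cdot)$. As $\overline w=0$ outside $K$, Proposition \ref{P: main}(a) applies to $\varphi=\beta u(\cdot+\zeta_0)$ and gives a contradiction. By Lemma \ref{L: arrival}, $\overline w\leq c_\lambda\alpha u_K$. In view of \eqref{E: peak}, this forces $\alpha>0$.

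Sending $\lambda\to0^+$ and using \eqref{E: order} and the continuity of $u_K$, we find that $W^{-4}\E T_L(x)-\alpha u_K(x/L)\to0$ uniformly in $x$. Lemma \ref{L: moments} with $|\lambda|$ small gives $\PP(|T_L(x)-\E T_L(x)|>\delta W^4/2)\leq2e^{-cW^4}$. A union bound over $O(L^2)$ sites finishes the proof.
\end{proof}

\section{Shrinking Subsolutions}\label{S: shrinking}

The estimates of this section hold for every normal direction.

\subsection{A Barrier Lemma} The constant $\delta_0=\delta_0(d,s)>0$ below is fixed in the proof of Lemma \ref{L: one site}.

\begin{definition} A function $\psi:\Z^d\to\R$ is \emph{$\beta$-tame at $x$} if there are $\ell\geq1$, $\Xi\in[1,\infty]$, $q\in\R^d$, and a nondecreasing $\omega:[0,\infty)\to[0,\infty)$ such that
\begin{gather*}
\|q\|\leq\ell^{d-1},\qquad\int_1^\infty\omega(k)k^{-2-s}\,dk+\ell^{d+s}\Xi^{-s}\leq\delta_0,\\
\psi(x+y)\geq\psi(x)+\langle q,y\rangle-\beta-\omega(\|y\|/\ell)\quad\text{if }\|y\|\leq\Xi.
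\end{gather*}
\end{definition}

\begin{remark}\label{R: tame} Suppose $s>1$, $\psi\in C^{1,1}(\R^d)$, $\|D\psi(x)\|\leq\ell^{d-1}$, and $\|D^2\psi\|_\infty\leq\beta'\ell^{-2}$. Then $\psi$ is $\beta$-tame at $x$ for some $\beta=\beta(\beta',d,s)$. Take $\Xi=\infty$ and $\omega(k)=(\beta'k^2-\beta)_+$.
\end{remark}

\begin{lemma}\label{L: one site} For each $\beta\geq0$, there is a $\Gamma(\beta)\geq1$ with the following property. If $A$ is a random finite set with $\PP(y\notin A)\leq e^{-\psi(y)}$ for all $y$, and $\psi$ is $\beta$-tame at $x$, then $\PP(H_A(x)<0)\leq\Gamma(\beta)e^{-\psi(x)}$.
\end{lemma}

\begin{proof} Let $w$ be a shortest nonzero vector of $\Z^d$ with $|\langle q,w\rangle|\leq1$. Minkowski's convex body theorem gives $\|w\|\leq C\ell$.

The lattice points in any slab $\{j\leq\langle q,\cdot\rangle\leq j+1\}$ are $\|w\|$-separated. Hence, for $k\geq1$, at most $Ck^d$ of them lie in $\overline B(0,k\|w\|)$. If $\|q\|\geq1$, the slab has thickness at most $\|w\|$ and the bound improves to $Ck^{d-1}$. If $\|q\|<1$, then $\|w\|=1$. In both cases, for $h\geq0$,
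\begin{equation}\label{E: count}
\#\{y\in\Z^d\mid\|y\|\leq k\|w\|,\ |\langle q,y\rangle|\leq h\}\leq C(k^d+hk^{d-1}).
\end{equation}
For $k_0\geq1$, let $F$ be the symmetric set of lattice vectors
\[
F=\{\|y\|>\Xi\}\cup\{\|y\|>k_0\|w\|,\ |\langle q,y\rangle|\leq2\omega(\|y\|/\ell)\}.
\]
Summing \eqref{E: count} over dyadic shells, we obtain
\[
\frac{J(F)}{J(w)}\leq C\ell^{d+s}\Xi^{-s}+C\sum_{k=k_0,2k_0,4k_0,\dots}\big(k^{-s}+k^{-1-s}\omega(Ck)\big)\leq C(\delta_0+k_0^{-s}).
\]
Fix $k_0$ and $\delta_0$, depending on $d$ and $s$, so that $J(F)\leq J(w)$. In particular, $\pm w\notin F$.

Form a set $S$ from $w$, $-w$, and one member $y$ with $\langle q,y\rangle\geq0$ of each other pair $\pm y\notin F\cup\{0\}$. Then $2J(S)-J(\Z^d)=2J(w)-J(F)\geq J(w)$, so
\[
H_A(x)\geq J(w)-2\sum_{y\in S}J(y)\chi_{\{x+y\notin A\}}.
\]
It follows that
\[
\PP(H_A(x)<0)\leq\sum_{y\in S}\min\{1,2J(y)/J(w)\}\,e^{-\psi(x+y)}.
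\]
Every $y\in S$ satisfies $\psi(x+y)\geq\psi(x)+\frac12|\langle q,y\rangle|-\beta-C$. For $\|y\|>k_0\|w\|$, this holds because $y\notin F$. For the other $y$, it holds because the integral condition bounds $\omega(Ck_0)$. Finally, the bound $Ck^d$ shows that the sum of $\min\{1,2J(y)/J(w)\}$ over any one slab is at most $C$. Summing over the slabs proves the lemma.
\end{proof}

\begin{lemma}\label{L: barrier} Let $D$ be finite and $\psi(x,t)=\psi_0(x)-tV(x)$ for $0\leq t\leq t_0$, where $V>0$ and $\psi_0\leq0$ on $\Z^d\setminus D$. Suppose that, whenever $\psi(x,t)>0$, the function $\psi(\cdot,t)$ is $\beta$-tame at $x$ for some $\beta$ with $\Gamma(\beta)<V(x)$. Then
\[
\PP(T_D(x)\leq t)\leq e^{-\psi(x,t)}\quad\text{for }x\in\Z^d,\ 0\leq t\leq t_0.
\]
\end{lemma}

\begin{proof} The claim is trivial for $x\notin D$. For $x\in D$, the function $p_x(t)=\PP(T_D(x)\leq t)$ is smooth, starts at $0$, and stays below $1$. If the claim fails, there is a first time $t>0$ at which $p_x(t)=e^{-\psi(x,t)}$ for some $x\in D$. Then $\psi(x,t)>0$ and $p_x'(t)\geq V(x)e^{-\psi(x,t)}$. On the other hand, Lemma \ref{L: one site} gives $p_x'(t)\leq\PP(H_{D_t}(x)<0)\leq\Gamma(\beta)e^{-\psi(x,t)}$, a contradiction.
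\end{proof}

\subsection{Balls}

\begin{proof}[Proof of Proposition \ref{P: lower}] Let $\psi_0(x)=\ell^{d-1}(L^2-\|x\|^2)/(2L)$. On $D$, we have $\|D\psi_0\|\leq\ell^{d-1}$. The Taylor remainder for a step of length $k\ell$ is $k^2\ell^{d+1}/(2L)$.

If $s>1$, take $\ell=L^{1/(d+1)}$ and use Remark \ref{R: tame}. If $s\leq1$, take $\Xi=L$ and $\omega(k)=\min\{k,L/\ell\}^2\ell^{d+1}/L$. The quantity that must be bounded by $\delta_0$ is then at most $C\ell^{d+s}L^{-s}$ for $s<1$, and at most $C\ell^{d+1}L^{-1}\log L$ for $s=1$. Accordingly, take $\ell=cL^{s/(d+s)}$ or $\ell=c(L/\log L)^{1/(d+1)}$.

In each case, Lemma \ref{L: barrier} applies with a constant $V=V(d,s)$. It gives $\PP(T_D(0)\leq t)\leq\exp(Vt-L\ell^{d-1}/2)$, and therefore $\tau_D(0)\geq cL\ell^{d-1}$.
\end{proof}

\subsection{Nearly Flat Interfaces} The next result is all we will know in resonant directions. It says that a boundary point with curvature of order $1/M$ initially moves with speed $O(M^{-1/3})$, even if the boundary is much more curved farther away.

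\begin{prop}\label{P: flat} Let $d=2$ and $s>1$. There is a $c_*=c_*(s)>0$ such that, for all $M\geq8$ and $Q\geq1$, there is an $R_0\geq1$ with the following property. If $R_0\leq R\leq W^2/Q$, $n\in S^1$, and
\[
D=\{y\in\Z^2\mid W\langle y,n\rangle+R>f(\|y\|/W)\},\qquad f(\rho)=\frac{8\rho^2}{M}+Q\Big(\rho-\frac R2\Big)_+^2,
\]
then $D\subseteq\overline B(0,8L/Q)$ and $\tau_D(0)\geq c_*M^{1/3}R$.
\end{prop}

\begin{proof} Write $\rho=\|y\|/W$. If $y\in D$ and $\rho\geq R$, then $Q\rho^2/4\leq W^2\rho+R\leq2W^2\rho$. Hence $\rho\leq8W^2/Q$ throughout $D$, which is the first claim. It also gives $f'(\rho)\leq32W^2$ on $D$.

Put $b=M^{1/3}$. For constants $\Gamma_0,\Gamma_1\geq1$ to be chosen and $0\leq t\leq bR$, let
\[
\psi(y,t)=b\big(W\langle y,n\rangle+R-f(\rho)\big)-t\big(\Gamma_0+\Gamma_1\rho^2/R^2\big).
\]
Suppose $R\geq2M\Gamma_1$. Then $\|D\psi\|\leq\ell:=34bW$ on $D$. The Taylor remainder for a step of length $k\ell$ is at most
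\[
(9b/M+bQ)\,k^2\ell^2/W^2=34^2(9+QM)k^2.
\]
As in Remark \ref{R: tame}, $\psi(\cdot,t)$ is $\beta_1$-tame on $D$ for some $\beta_1=\beta_1(Q,M,s)$.

At points with $\rho\leq R/4$, the term $QMk^2$ is present only when $k\geq R/(136b)$. Since $s>1$, its contribution to $\int\omega(k)k^{-2-s}\,dk$ tends to $0$ as $R\to\infty$. For large $R$, the function $\psi(\cdot,t)$ is therefore $\beta_0$-tame at these points, with $\beta_0$ depending only on $s$.

Choose $\Gamma_0=\Gamma(\beta_0)+1$ and $\Gamma_1=16\Gamma(\beta_1)$. Lemma \ref{L: barrier} gives $\PP(T_D(0)\leq t)\leq e^{\Gamma_0t-bR}$. Taking $t=bR/(2\Gamma_0)$ proves the result with $c_*=1/(4\Gamma_0)$.
\end{proof}

\section{Proof of Proposition \ref{P: upper}}\label{S: upper}

Throughout this section, $A\subseteq\overline B(0,L)\cap\Z^d$.

\subsection{The Case $s\geq1$}\label{S: width} Let $h_A(n)=\max_{x\in A}\langle x,n\rangle$, and let $F(A)\in[0,L]$ be its average over $S^{d-1}$. Assume $A$ has at least two points.

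For $p\in B(0,L)$, choose measurably a point $x(p)\in A$ farthest from $p$. Then $\langle x(p)-x(p'),p-p'\rangle\leq0$, so the map $q(p)=x(p)-p$ is injective. It is a piecewise translation, so it preserves volume, and its image lies in $B(0,2L)\setminus\{0\}$. Thus the directions $n=q(p)/\|q(p)\|$ fill a subset of $S^{d-1}$ of measure at least $2^{-d}$. For such a direction, $x=x(p)$ is an extreme point, and
\begin{equation}\label{E: cap}
\|y\|^2\leq-4L\langle n,y\rangle\quad\text{whenever }x+y\in A.
\end{equation}

Let $v=c_0L^{-(d-1)/(d+1)}$. Discard the directions $n$ for which some $y\in\Z^d$ with $0<\|y\|\leq2\sqrt{Lv}$ satisfies $|\langle n,y\rangle|\leq v$. Their measure is at most
\[
\sum_{0<\|y\|\leq2\sqrt{Lv}}\frac{Cv}{\|y\|}\leq Cv(Lv)^{(d-1)/2}\leq2^{-d-1}
\]
if $c_0$ is small. For each remaining direction, \eqref{E: cap} gives $h_{A\setminus\{x\}}(n)\leq h_A(n)-v$. Therefore
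\[
\sum_{x\text{ unstable}}\big(F(A)-F(A\setminus\{x\})\big)\geq2^{-d-1}v.
\]
By Dynkin's formula, the expected time until one site is left is at most $2^{d+1}L/v=CL^z$. The last site is removed at rate one.

\subsection{The Case $s<1$} Let $\ell=L^{s/(d+s)}$. For $x\in A$, the set $O_A(x)$ contains all $y$ with $\|y\|>2L$, so $J(O_A(x))\geq c_1L^{-s}$. Put $k(y)=\min\{1,2L^sJ(y)/c_1\}$. By \eqref{E: pairing}, for any $n\in S^{d-1}$,
\begin{equation}\label{E: stable}
\sum_{\langle n,y\rangle\geq0}k(y)\chi_A(x+y)\geq1\quad\text{if }x\in A\text{ is not unstable}.
\end{equation}
The average over $n$ of $\sum_yk(y)e^{-|\langle n,y\rangle|/v}$ is at most $Cv\sum_{y\neq0}k(y)/\|y\|\leq Cv\ell^{d-1}$. With $v=c\ell^{1-d}$, we can thus fix an $n$ for which this sum is at most $1/2$.

Let $F(A)=\sum_{x\in A}e^{\langle n,x\rangle/v}$. By \eqref{E: stable}, the sites that are not unstable contribute at most half of $F(A)$. Hence $\E F(A_t)\leq CL^de^{L/v-t/2}$. Since $F\geq e^{-L/v}$ on nonempty sets, $\PP(\mathcal T_L>t)\leq CL^de^{2L/v-t/2}$. This gives $\E\mathcal T_L\leq CL/v\leq CL^z$. \qed

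\section{The Cell Problem}\label{S: cell}

In Sections \ref{S: cell}--\ref{S: resonant}, $d=2$ and $s>1$. Let $\mathcal X$ be the space of unimodular lattices in $\R^2$, with a metric inducing its usual topology and its $SL_2(\R)$-invariant probability measure $\mu$. The \emph{cell coordinates} in the direction $\theta$ are
\[
g_{L,\theta}\,y=\big(W^{-1}\langle y,n^\perp(\theta)\rangle,\ W\langle y,n(\theta)\rangle\big),\qquad\Lambda_L(\theta)=g_{L,\theta}\Z^2\in\mathcal X.
\]
We need two classical facts.
\begin{itemize}
\item[(F1)] The shears $\sigma_b(Y)=(Y_1,Y_2+bY_1)$, $b\in\R$, act ergodically on $(\mathcal X,\mu)$ \cite{Moore}.
\item[(F2)] If $\theta$ is uniform on $[0,2\pi)$, the law of $\Lambda_L(\theta)$ converges weakly to $\mu$ as $L\to\infty$. This is the equidistribution of large circles in the unit tangent bundle of the modular surface \cite{EM}.
\end{itemize}

\subsection{Erosion of a Parabola} Let $\Lambda\in\mathcal X$ have no nonzero vector with $Y_1=0$, as is true for almost every lattice. Put $J_0(Y)=|Y_1|^{-2-s}$ for $Y\in\Lambda\setminus\{0\}$ and $J_0(0)=0$. Let $P$ be the closed epigraph of a strictly convex quadratic function of $Y_1$. The main example is
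\[
P(\kappa,N)=\{Y_2\geq\kappa Y_1^2/2-N\}.
\]
For $A\subseteq\Lambda$ with $A\setminus P$ finite, the set $I_A(X)$ is finite. Thus
\[
H_A(X)=J_0(I_A(X))-J_0(O_A(X))\in[-\infty,\infty)
\]
is well defined and increases with $A$.

Let $(\xi_X)_{X\in\Lambda}$ be independent mean-one exponential variables. Set $T^k=0$ on $\Lambda\setminus P$ for every $k\geq0$. On $\Lambda\cap P$, set $T^0=\infty$ and
\[
T^{k+1}(X)=\xi_X+\inf\{t\geq0\mid H_{\{T^k>t\}}(X)<0\}.
\]
This sequence decreases to a limit $T$. For $A\subseteq P$, the inequality $H_A(X)<0$ is guaranteed by the absence from $A$ of finitely many points. Each of these points with $T\leq t$ satisfies $T^k\leq t'$ for any $t'>t$ and large $k$. Consequently,
\begin{equation}\label{E: fixed point}
H_{\{T>t\}}(X)<0\quad\Longrightarrow\quad T(X)\leq\xi_X+t.
\end{equation}

Define $\Theta(\Lambda,P)=\E T(0)\in[0,\infty]$. It is Borel in $\Lambda$ and increasing in $P$. It is unchanged if a shear, or a map $Y\mapsto(Y_1/b,bY_2)$, is applied to both $\Lambda$ and $P$, because these maps multiply $J_0$ by a constant.

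\begin{prop}\label{P: generic} There are an $\alpha\in[0,\infty]$ and a shear-invariant Borel set $\mathcal G\subseteq\mathcal X$ of full measure such that
\[
\limsup_{N\to\infty}N^{-1}\Theta(\Lambda,P(\kappa,N))=\alpha\kappa^{-1/3}\quad\text{for all }\Lambda\in\mathcal G,\ \kappa>0.
\]
\end{prop}

\begin{proof} Denote the left side by $\alpha(\Lambda,\kappa)$. It is nonincreasing in $\kappa$. If $\kappa'<\kappa$, then $\sigma_b^{-1}P(\kappa,N)\subseteq P(\kappa',N+C)$, with $C$ independent of $N$. Hence $\alpha(\sigma_b\Lambda,\kappa)\leq\alpha(\Lambda,\kappa')$. The function $\alpha^+(\Lambda,\kappa)=\inf_{\kappa'<\kappa}\alpha(\Lambda,\kappa')$ is therefore shear-invariant. By (F1), it is almost everywhere equal to a constant $\bar\alpha(\kappa)$.

The map $Y\mapsto(Y_1/b,bY_2)$ preserves $\mu$ and sends $P(\kappa,N)$ to $P(b^3\kappa,bN)$. Thus $\bar\alpha(b^3\kappa)=\bar\alpha(\kappa)/b$, that is, $\bar\alpha(\kappa)=\alpha\kappa^{-1/3}$ with $\alpha=\bar\alpha(1)$. Let $\mathcal G$ consist of the lattices without vertical vectors for which $\alpha^+(\Lambda,\kappa)=\bar\alpha(\kappa)$ at every rational $\kappa>0$. The claim follows by monotonicity in $\kappa$.
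\end{proof}

We call the lattices in $\mathcal G$ \emph{generic}. We will not need to know that the upper limit is a limit, because a contact point gives information for every $N$ at once.

\subsection{Passage to the Limit} Consider a sequence $L\to\infty$ and angles $\theta_L$ such that $\Lambda_L(\theta_L)\to\Lambda\in\mathcal G$. Write $g_L=g_{L,\theta_L}$.

\begin{prop}\label{P: transfer} Let $r,\kappa>0$ and $N\geq1$.
\begin{itemize}
\item[(a)] If $D_L$ is a finite subset of $\{y\in\Z^2\mid g_Ly\in P(\kappa,N)\text{ or }\|y\|>rL\}$, then
\[
\limsup\tau_{D_L}(0)\leq\Theta(\Lambda,P(\kappa,N)).
\]
\item[(b)] If $D_L=\{y\in\Z^2\mid g_Ly\in P(\kappa,N)\text{ and }\|y\|\leq rL\}$ and $\kappa'>\kappa$, then
\[
\liminf\tau_{D_L}(0)\geq\Theta(\Lambda,P(\kappa',N-1)).
\]
\end{itemize}
\end{prop}

\begin{proof} Write $\Lambda_L(\theta_L)=U_L\Lambda$ with $U_L\to\mathrm{Id}$, and identify $Y\in\Lambda$ with the site $y=g_L^{-1}U_LY$. Using \eqref{E: static}, construct all the erosions from the same variables $(\xi_X)$. Let $T^{(L)}$ and $A^L_t$ be the removal times and the erosion of $D_L$. We may replace $J$ by
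\[
J_L(Y)=W^{2+s}J(y)=\big((U_LY)_1^2+W^{-4}(U_LY)_2^2\big)^{-(2+s)/2},
\]
which converges pointwise to $J_0$. Since $s>1$, for every $\rho>0$,
\begin{equation}\label{E: far}
J_L(\{\|y\|>\rho L\})\leq C\rho^{-s}W^{2-2s}\to0.
\end{equation}
Note also that a fixed $X\in\Lambda$ corresponds to a site of norm $O(W)$.

\emph{Proof of (a).} Let $T^k$ and $T$ be associated with $P=P(\kappa,N)$. We claim that $\limsup T^{(L)}(X)\leq T^k(X)$ for all $X$ and $k$. If $X\notin P$, then $X\notin D_L$ for large $L$. This also settles the case $k=0$.

Assume the claim for $k$. Let $X\in P$, $A=\{T^k>t\}$, $H_A(X)<0$, and $t'>t$. Each point of $\Lambda\setminus A$ is outside $A^L_{t'}$ for large $L$. Moreover, $I_{A^L_{t'}}(X)$ lies in the union of $\{\|y\|>rL/2\}$ and a fixed finite set. By \eqref{E: far} and Fatou's lemma,
\[
\limsup J_L(I_{A^L_{t'}}(X))\leq J_0(I_A(X))<J_0(O_A(X))\leq\liminf J_L(O_{A^L_{t'}}(X)).
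\]
Thus $T^{(L)}(X)\leq\xi_X+t'$ for large $L$, which proves the claim for $k+1$.

It follows that $\limsup T^{(L)}(0)\leq T(0)$. For $\lambda>0$, Lemma \ref{L: moments}, Fatou's lemma, and Jensen's inequality give
\[
\liminf(1+\lambda)^{-\tau_{D_L}(0)}\geq\E e^{-\lambda T(0)}\geq e^{-\lambda\Theta(\Lambda,P)}.
\]
Take logarithms and send $\lambda\to0^+$.

\emph{Proof of (b), Step 1: sites far inside survive.} Fix $t_0,\epsilon>0$ and $\kappa''\in(\kappa,\kappa')$. In the coordinates $Y=g_Ly$, consider
\[
\psi_0=Y_2-\kappa Y_1^2/2-C_1W^{-4}Y_2^2.
\]
For $C_1$ large, the lattice points of $\{\psi_0>0\}$ belong to $D_L$. As a function of $y$, $\psi_0$ has gradient $O(W)$ on this set and Hessian $O(W^{-2})$. Remark \ref{R: tame} and Lemma \ref{L: barrier} give $\PP(y\notin A^L_{t_0})\leq e^{Ct_0-\psi_0(y)}$.

If $r'$ is small, then $\psi_0\geq cY_2$ at the sites with $Y\in P(\kappa'',0)$ and $\|y\|\leq r'L$. The lattices $\Lambda_L(\theta_L)$ are uniformly separated. By a union bound, there is thus an $h>0$ such that, with $P''=P(\kappa'',-h)$, the event
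\[
E_L=\{A^L_{t_0}\text{ contains every }y\text{ with }g_Ly\in P''\text{ and }\|y\|\leq r'L\}
\]
has probability at least $1-\epsilon$ for all large $L$.

\emph{Step 2: comparison.} Now let $T$ be associated with $P'=P(\kappa',N-1)$. Fix the values of $(\xi_X)$. Consider any subsequence along which $E_L$ holds and $T^{(L)}$ converges pointwise to some $T_*:\Lambda\to[0,\infty]$. We claim that $T_*\geq\min\{T,t_0\}$.

We have $T_*\geq t_0$ in $\operatorname{int}P''$, and $P'\setminus\operatorname{int}P''$ is bounded. So the claim can fail at only finitely many points, all in $P'$. Suppose it fails, and let $X$ be such a point with $T_*(X)$ minimal. Since $P'\subseteq\operatorname{int}P(\kappa,N)$, we have $X\in D_L$ for large $L$, and hence $T_*(X)\geq\xi_X$.

Take $t\in(T_*(X)-\xi_X,T_*(X))$. By \eqref{E: static}, $H_{A^L_t}(X)<0$ for large $L$. Let $A=\{T>t\}$. By the minimality of $T_*(X)$, we have $T_*>t$ on $A$. The region $\operatorname{int}P''\setminus P'$ contains arbitrarily large discs, so it contains a point $X'\in\Lambda$. Each point of $A'=A\cup\{X'\}$ lies in $A^L_t$ for large $L$. In particular,
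\[
J_0(I_{A'}(X))\leq\liminf J_L(I_{A^L_t}(X)).
\]

Because $E_L$ holds, each $Y\in O_{A^L_t}(X)$ satisfies either $\|y\|>r'L/2$ or
\[
|(U_LY)_2|\leq C\big(1+(U_LY)_1^2\big).
\]
Vectors of the first kind are negligible by \eqref{E: far}. For $k\geq1$, there are $O(k^3)$ vectors of the second kind with $|(U_LY)_1|\leq k$, and they lie in a finite set independent of $L$. Summing over dyadic scales, those with $|(U_LY)_1|>k$ have total weight $O(k^{1-s})$. Therefore
\[
\limsup J_L(O_{A^L_t}(X))\leq J_0(O_{A'}(X)).
\]
We conclude that $H_{A'}(X)\leq0$. Deleting $X'$ lowers a finite field by $2J_0(X'-X)>0$, so $H_A(X)<0$. Now \eqref{E: fixed point} gives $T(X)\leq\xi_X+t$. Letting $t$ decrease to $T_*(X)-\xi_X$ yields $T(X)\leq T_*(X)$, a contradiction.

The claim and a diagonal argument show that $\big(\min\{T(0),t_0\}-T^{(L)}(0)\big)_+\chi_{E_L}\to0$ almost surely. Hence $\liminf\tau_{D_L}(0)\geq\E\min\{T(0),t_0\}-\epsilon t_0$. Send $\epsilon\to0^+$ and then $t_0\to\infty$.
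\end{proof}

\section{Generic Contact Points}\label{S: generic}

We now prove Proposition \ref{P: main}, with $\alpha$ as in Proposition \ref{P: generic}. After adding $\pm\|x-x_0\|^4$ to $\varphi$, we may assume that the extremum is strict.

\subsection{Choice of Parameters} Fix $\kappa_1\in(0,\kappa)$ in case (a), and $\kappa_1>\kappa$ in case (b). Let $\eta>0$ satisfy
\begin{equation}\label{E: eta}
\eta\leq\tfrac14\min\{a,a\kappa\},\qquad\eta(\kappa_1+2)\leq\tfrac12a|\kappa-\kappa_1|.
\end{equation}
Write $|Y|_*=|Y_2|+Y_1^2$. Choose $r>0$ so small that the following hold. The extremum is strict on $\overline B(x_0,3r)$, and the level curves of $\varphi$ have curvature at least $\kappa/2$ there. In case (b), this ball lies in $K$. Finally, if $p\in B(x_0,2r)$, $n(\theta)$ is the direction of $D\varphi(p)$, $\|y\|\leq2rL$, and $Y=g_{L,\theta}\,y$, then
\begin{equation}\label{E: taylor}
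\Big|W^4\big(\varphi(p+y/L)-\varphi(p)\big)-a\big(Y_2-\kappa Y_1^2/2\big)\Big|\leq\eta|Y|_*.
\end{equation}
This is Taylor's formula. Indeed, $W^{-4}|Y_2|\leq2r$, so the terms $W^{-2}Y_1Y_2$ and $W^{-4}Y_2^2$ are $O(\sqrt r\,|Y|_*)$.

Next, fix $M\geq8$ and $Q\geq1$ with
\begin{equation}\label{E: M}
M>2/\kappa,\qquad c_*M^{1/3}>3a,\qquad Q\geq\max\{16\kappa,8/r\}.
\end{equation}
The last parameter is $\epsilon>0$. We require $\epsilon\leq1/Q$ and $M\epsilon\leq r/2$, and will decrease it once more below.

\subsection{Perturbation of the Contact Point} Choose a compact $G\subseteq\mathcal G$ with $\mu(G)>1-\epsilon/(2\pi)$. By (F2), there are $\delta_L\to0$ such that, for large $L$, the open set of \emph{resonant directions}
\[
\mathcal R_L=\{\theta\in\R/2\pi\Z\mid\operatorname{dist}(\Lambda_L(\theta),G)>\delta_L\}
\]
has length at most $\epsilon$. This set is invariant under $\theta\mapsto\theta+\pi$.

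We translate $\varphi$ by the elements of a small convex set whose boundary has positive length only in resonant directions. Let $Z_L$ be the symmetric compact convex set with support function
\[
p\mapsto\frac M4\int_{\mathcal R_L}|\langle p,n'(\vartheta)\rangle|\,d\vartheta.
\]
This function is differentiable away from $0$. Hence $\langle n(\theta),\cdot\rangle$ has a unique maximizer on $Z_L$, namely the gradient
\[
\gamma(\theta)=\frac M2\int_{\theta-\pi}^\theta\chi_{\mathcal R_L}(\vartheta)\,n'(\vartheta)\,d\vartheta.
\]
We have $Z_L\subseteq B(0,M\epsilon)$ and $\gamma'=M\chi_{\mathcal R_L}n'$ almost everywhere. On each interval of $\mathcal R_L$, the curve $\gamma$ is thus a circular arc of radius $M$.

Let $m=m_L^\lambda$ in case (a) and $m=m_L^{-\lambda}$ in case (b). Restrict to a sequence $L\to\infty$ realizing $\overline w(x_0)$ or $\underline w(x_0)$, respectively. Let $(x_L,\zeta_L)$ be a maximizer in case (a), and a minimizer in case (b), of
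\[
m(x)-W^4\varphi(x/L+\zeta),\qquad x\in\Z^2\cap L\overline B(x_0,3r),\quad\zeta\in Z_L.
\]
Since the extremum at $x_0$ is strict, $x_L/L$ and $W^{-4}m(x_L)$ are as close as we wish to $x_0$ and to the value of the half-relaxed limit there, provided $\epsilon$ is small and $L$ is large. Fix $\epsilon$ so that $\|x_L/L-x_0\|<r$ and, in case (a), $m(x_L)\to\infty$.

Put $p_L=x_L/L+\zeta_L$, and let $n(\theta_L)$ be the direction of $D\varphi(p_L)$. In the rest of the proof, $Y=g_{L,\theta_L}\,y$.

\subsection{Contact from Above}

\begin{proof}[Proof of Proposition \ref{P: main}(a)] Here $\zeta_L$ minimizes $\varphi(x_L/L+\cdot)$ on $Z_L$, so $\zeta_L=-\gamma(\theta_L)$. If $\theta_L$ were resonant, the second derivative of $\theta\mapsto\varphi(x_L/L-\gamma(\theta))$ at $\theta_L$ would be at most
\[
M\|D\varphi(p_L)\|\,(1-M\kappa/2)<0,
\]
which contradicts minimality. Hence $\theta_L\notin\mathcal R_L$, and $\Lambda_L(\theta_L)\to\Lambda\in G$ along a subsequence.

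Fix $N\geq1$. Suppose $\|y\|\leq rL$ and $Y\notin P(\kappa_1,N)$, so that $Y_2=\kappa_1Y_1^2/2-S$ with $S>N$. By maximality, \eqref{E: taylor}, and \eqref{E: eta},
\[
m(x_L+y)-m(x_L)\leq a\big(Y_2-\kappa Y_1^2/2\big)+\eta|Y|_*\leq-(a-2\eta)N-\eta|Y|_*.
\]
The sum of $e^{-\lambda\eta|Y|_*}$ over $\Lambda_L(\theta_L)$ is bounded uniformly in $L$. Let $D_L$ be obtained from $(LK\cap\Z^2)-x_L$ by deleting the sites $y$ just considered. Then \eqref{E: outer restart} gives
\[
1\leq(1-\lambda)^{-\tau_{D_L}(0)}\big(e^{-\lambda m(x_L)}+Ce^{-\lambda(a-2\eta)N}\big),
\]
with $C$ independent of $N$. Sending $L\to\infty$ and using Proposition \ref{P: transfer}(a), we obtain
\[
c_\lambda\Theta(\Lambda,P(\kappa_1,N))\geq(a-2\eta)N-C\quad\text{for all }N\geq1.
\]
Since $\Lambda$ is generic, $c_\lambda\alpha\kappa_1^{-1/3}\geq a-2\eta$. Let $\eta\to0^+$ and then $\kappa_1\to\kappa$.
\end{proof}

\subsection{Contact from Below} In case (b), $\zeta_L$ maximizes $\varphi(x_L/L+\cdot)$ on $Z_L$, so $\zeta_L=\gamma(\theta_L)$. This time $\theta_L$ may be resonant. Define
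\[
R_L=W^2\operatorname{dist}(\theta_L,\mathcal R_L^c)\leq W^2/Q,
\]
and take $\theta_L'\notin\mathcal R_L$ at this distance from $\theta_L$. With $\vartheta=\theta_L-\theta_L'$, we have
\begin{equation}\label{E: rotation}
\Lambda_L(\theta_L)=\begin{pmatrix}\cos\vartheta&W^{-2}\sin\vartheta\\-W^2\sin\vartheta&\cos\vartheta\end{pmatrix}\Lambda_L(\theta_L').
\end{equation}
The next section rules out deeply resonant contact points.

\begin{prop}\label{P: resonant} The sequence $(R_L)$ does not tend to infinity.
\end{prop}

\begin{proof}[Proof of Proposition \ref{P: main}(b)] By Proposition \ref{P: resonant}, there is a subsequence along which the matrices in \eqref{E: rotation} converge to a shear and $\Lambda_L(\theta_L')$ converges to a point of $G$. Since $\mathcal G$ is shear-invariant, $\Lambda_L(\theta_L)\to\Lambda\in\mathcal G$.

Fix $N\geq1$, and let $D_L=\{y\in\Z^2\mid Y\in P(\kappa_1,N),\ \|y\|\leq rL\}$. Then $x_L+D_L\subseteq LK$. For $y\in D_L$, we have $Y_2=\kappa_1Y_1^2/2-N+S$ with $S\geq0$. By minimality, \eqref{E: taylor}, and \eqref{E: eta},
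\[
m(x_L+y)-m(x_L)\geq a\big(Y_2-\kappa Y_1^2/2\big)-\eta|Y|_*\geq-(a+2\eta)N+\eta|Y|_*.
\]
Thus \eqref{E: inner restart} gives $1\leq C(1+\lambda)^{-\tau_{D_L}(0)}e^{\lambda(a+2\eta)N}$, with $C$ independent of $N$. By Proposition \ref{P: transfer}(b), for every $\kappa_2>\kappa_1$,
\[
c_{-\lambda}\Theta(\Lambda,P(\kappa_2,N-1))\leq(a+2\eta)N+C\quad\text{for all }N\geq1.
\]
Since $\Lambda$ is generic, $c_{-\lambda}\alpha\kappa_2^{-1/3}\leq a+2\eta$. Let $\kappa_2\to\kappa_1$, then $\eta\to0^+$, and finally $\kappa_1\to\kappa$.
\end{proof}

\section{Resonant Contact Points}\label{S: resonant}

This section proves Proposition \ref{P: resonant}. Suppose that $R=R_L\to\infty$. We show that the contact is then nearly flat, and that this is incompatible with Proposition \ref{P: flat}.

\subsection{Flatness} For $|\vartheta|\leq R/W^2$, the point $\zeta_L+M(n(\theta_L+\vartheta)-n(\theta_L))$ belongs to $Z_L$. Multiplied by $L$ and written in cell coordinates, its displacement from $\zeta_L$ is
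\[
\Delta=\big(-MW^2\sin\vartheta,\ -MW^4(1-\cos\vartheta)\big),\qquad|\Delta_2|\leq\Delta_1^2/M.
\]
Using this point as a competitor for $\zeta_L$, we deduce from \eqref{E: taylor} that, for $\|y\|\leq rL$,
\[
m(x_L+y)-m(x_L)\geq a\Big(Y_2+\Delta_2-\frac\kappa2(Y_1+\Delta_1)^2\Big)-\eta|Y+\Delta|_*.
\]
If $|Y_1|\leq R$, we can choose $\vartheta$ so that $\Delta_1=-Y_1$. The right side is then at least $aY_2-\eta|Y_2|-2aY_1^2/M$. If $|Y_1|>R$, we take $\vartheta=0$, and it is at least $aY_2-\eta|Y_2|-a\kappa Y_1^2$.

Let $f$ and $D$ be as in Proposition \ref{P: flat}, with $n=n(\theta_L)$. Since $|Y_1|\leq\|y\|/W$ and $Q\geq16\kappa$, both cases give
\begin{equation}\label{E: flat contact}
m(x_L+y)-m(x_L)\geq aY_2-\frac a4|Y_2|-\frac a4f(\|y\|/W).
\end{equation}

\subsection{The Contradiction} By Proposition \ref{P: flat} and \eqref{E: M}, $D\subseteq\overline B(0,rL)$, so $x_L+D\subseteq LK$. For $y\in D$, put $S=Y_2+R$. Then $S>f(\|y\|/W)\geq8Y_1^2/M$, and \eqref{E: flat contact} gives
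\[
m(x_L+y)-m(x_L)\geq\frac a2S-\frac{5a}4R.
\]
The lattices $\Lambda_L(\theta_L')$ approach the compact set $G$, so they are uniformly separated. By \eqref{E: rotation}, $\Lambda_L(\theta_L)$ is $c/R$-separated and has at most $CR^2$ points in any unit square. Hence $\sum_{y\in D}e^{-\lambda aS/2}\leq CR^2$, and \eqref{E: inner restart} yields
\[
1\leq CR^2(1+\lambda)^{-\tau_D(0)}e^{5\lambda aR/4}.
\]
Since $\lambda/\log(1+\lambda)<2$, we get $\tau_D(0)\leq3aR$ for large $L$. However, Proposition \ref{P: flat} and \eqref{E: M} give $\tau_D(0)\geq c_*M^{1/3}R>3aR$. This contradiction proves Proposition \ref{P: resonant}, and with it Theorem \ref{T: main}. \qed

\appendix

\section{Exponential Moments}\label{A: moments}

\begin{proof}[Proof of Lemma \ref{L: moments}] Let $h(A)$ be the expectation of $T$ when the erosion starts from $A$. For $y$ unstable, let $\Delta_y=h(A)-h(A\setminus\{y\})$, which is nonnegative by monotonicity. If $h(A)>0$, conditioning on the first jump gives $\sum_y\Delta_y=1$. In particular,
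\begin{equation}\label{E: one step}
0\leq\Delta_y\leq1.
\end{equation}
Put $\beta=-\log(1-\lambda)$. By convexity,
\[
\sum_y(e^{-\beta\Delta_y}-1)\leq(e^{-\beta}-1)\sum_y\Delta_y=-\lambda.
\]
Hence $\exp(\lambda t+\beta h(A_t))$, stopped at $T$, is a supermartingale. Since $h(A_T)=0$, Fatou's lemma gives $\E e^{\lambda T}\leq e^{\beta h(A)}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L: restart}] Let $S$ be the first time at which $A_t\subseteq D$. The strong Markov property, Lemma \ref{L: moments}, and monotonicity give $\E e^{\lambda T_A(x)}\leq(1-\lambda)^{-\tau_D(x)}\E e^{\lambda S}$. Either $S=0$ or $S=T_A(y)$ for some $y\in A\setminus D$, which proves \eqref{E: outer restart}.

Now let $S=\min_{y\in D}T_A(y)\leq T_A(x)$. The site $y$ removed at time $S$ is unstable for a superset of $D$, hence for $D$. Also $A_S\supseteq D\setminus\{y\}$. By \eqref{E: one step}, $\tau_{A_S}(x)\geq\tau_D(x)-1$. The strong Markov property and Lemma \ref{L: moments} give $\E e^{-\lambda T_A(x)}\leq(1+\lambda)^{1-\tau_D(x)}\E e^{-\lambda S}$, which implies \eqref{E: inner restart}.
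\end{proof}

\section{Arrival Times}\label{A: arrival}

Let $\Omega\subseteq\R^2$ be a smooth convex body with positive curvature. Under the flow $V=\kappa^{1/3}$, its boundary stays smooth and positively curved, and shrinks to a point $x^*$ in finite time \cite{ST,Andrews}. The arrival time $u_\Omega$, extended by zero, is therefore continuous and has a unique maximum at $x^*$. In $\operatorname{int}\Omega\setminus\{x^*\}$, it is smooth and satisfies $\|Du_\Omega\|\kappa^{1/3}=1$. It increases with $\Omega$ by the comparison principle, and $u_{b\Omega}(bx)=b^{4/3}u_\Omega(x)$. The next lemma defines $u_K$ for a general convex body.

\begin{lemma}\label{L: arrival} Let $K$ be compact and convex with nonempty interior. Then
\[
u_K:=\sup_{\Omega\subseteq\operatorname{int}K}u_\Omega=\inf_{\operatorname{int}\Omega\supseteq K}u_\Omega,
\]
where $\Omega$ ranges over smooth convex bodies with positive curvature. The function $u_K$ is continuous.
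\end{lemma}

\begin{proof} Denote the supremum by $u_-$ and the infimum by $u_+$. Then $u_-\leq u_+$, the function $u_-$ is lower semi-continuous, and $u_+$ is upper semi-continuous. It suffices to prove $u_+\leq u_-$.

Let $x\in\operatorname{int}K$ and $b>1$. There is an $\Omega\subseteq\operatorname{int}K$ whose dilation by $b$ about $x$ contains $K$ in its interior. Hence $u_+(x)\leq b^{4/3}u_-(x)$, and we let $b\to1$.

If $x\notin\operatorname{int}K$, take a unit vector $n$ with $\langle y-x,n\rangle\leq0$ for all $y\in K$. For $\rho\geq1$, the open disc with center $x-\rho n$ and radius $\rho+C/\rho$ contains $K$. Thus $u_+(x)\leq\frac34\big((\rho+C/\rho)^{4/3}-\rho^{4/3}\big)$, which tends to $0$ as $\rho\to\infty$.
\end{proof}

\end{document}
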